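\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\TC}{\mathbb{T}^{\mathbb{C}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\uu}{\mathbf{u}}

\title{Extremal K\"ahler metrics on toric fibrations with singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study extremal metrics in arbitrary K\"ahler classes on toric fibrations over a curve with singular fibers, that is, on compact K\"ahler manifolds with a Hamiltonian torus action of complexity one. When the extremal affine function satisfies an explicit upper bound, for instance when it is non-positive, we show that existence is decided by the moment polytope alone, with suitable weights. In general one polyhedron must be added for each singular fiber, and existence depends neither on the complex structure of the curve nor on the position of these fibers. As an application, we extend LeBrun's theorem on scalar-flat K\"ahler surfaces to threefolds. If the base has positive genus, the general fiber is $\PP^2$ and all fibers are reduced, the total scalar curvature and the Futaki invariant are the only obstructions to a scalar-flat K\"ahler metric. The analogous statement fails in dimension four, but holds in all higher dimensions for blow-ups at points with weights in an explicit range.
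\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Calabi \cite{Cal} asked which K\"ahler classes contain an extremal metric. The Yau--Tian--Donaldson correspondence is now known, in uniform versions, for polarized manifolds \cite{Li,BJ,Tr1}, and for arbitrary K\"ahler classes in the absence of automorphisms \cite{Tr2}. Uniformity cannot be dropped \cite{Liu}. These results involve all test configurations, and it remains difficult to decide whether a given class is stable, see \cite{Del2}.

Criteria on a moment polytope are known for toric and spherical manifolds \cite{Don,ZZ,CC,Del}, and for the semi-simple principal toric fibrations of \cite{ACGT} by the work of Jubert \cite{Jub}. Jubert and Yin \cite{JY} treated projective bundles over a curve. These fibrations are locally trivial, and their extremal metrics are given by the generalized Calabi ansatz. The ansatz is lost as soon as one blows up a point, which creates a singular fiber.

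Toric fibrations over a curve with singular fibers are the manifolds with a torus action of complexity one. Their K-stability was described in the anticanonical class by Ilten--S\"u\ss{} \cite{IS2}, and by Li--Li \cite{LL} for reductive groups. For other classes, the model result is due to LeBrun \cite{LeB}, see also \cite{LS}. Blow up a split ruled surface of genus at least two at points of a fixed section. Then a K\"ahler class contains a scalar-flat metric if and only if its total scalar curvature and its Futaki invariant vanish. The proof uses an ansatz specific to surfaces. In higher dimensions, gluing methods \cite{APS} apply when the exceptional divisors are sufficiently small.

\subsection{Main results}
Throughout, $X$ is a compact K\"ahler manifold of dimension $n=r+1\geq2$, $\T$ is an $r$-dimensional torus in its reduced automorphism group, and $\alpha$ is a K\"ahler class. We assume that $X$ is not toric, so that $\T$ is maximal. We denote by $P$ the moment polytope and by $\ell$ the extremal affine function.

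There is a rational quotient $\pi:X\dashrightarrow C$ onto a curve of genus $\g$. A fiber $\pi^*x=\sum m_DD$ is called \emph{singular} if it is not a prime divisor. The moment images of its components subdivide $P$, and we put $m_x(p)=m_D$ on the image of $D$. The reduced space at a general $p\in P$ is the curve $C$, with an area $V(p)$ and with orbifold Euler characteristic
\[
\chi(p)=2-2\g-\sum_{x\in C}\Big(1-\frac1{m_x(p)}\Big).
\]
For a convex piecewise linear function $f$ on $P$ we set
\begin{gather}
\F_P(f):=2\int_{\partial P}fV\,d\sigma+\int_P f\,(2\chi-\ell V)\,dp,\label{FP}\\
\|f\|:=\inf_{a\leq f,\ a\text{ affine}}\int_P(f-a)V\,dp,\notag
\end{gather}
where $dp$ and $d\sigma$ are the lattice measures. The function $\ell$ is determined by the vanishing of $\F_P$ on affine functions.

\begin{itheorem}\label{thm1}
Let $\bar m$ be the largest multiplicity of a component of a fiber. Suppose that $\bar m\,\ell\,V<4$ on $P$, as is the case if $\ell\leq0$. Then the following statements are equivalent:
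\begin{enumerate}
\item $\alpha$ contains an extremal K\"ahler metric;
\item there is $\lambda>0$ such that $\F_P(f)\geq\lambda\|f\|$ for all convex piecewise linear $f$ on $P$.
\end{enumerate}
\end{itheorem}

Without the bound on $\ell$, a single singular fiber can destabilize $X$ although (2) holds, see Remark \ref{chain}. We deduce Theorem \ref{thm1} from a statement with no such bound. Each singular fiber has a moment polyhedron $\Delta_i\subset P\times\R$, $1\leq i\leq k$. In Definition \ref{def-stable} we add Donaldson's functionals of these polyhedra to $\F_P$.

\begin{itheorem}\label{thm2}
The class $\alpha$ contains an extremal K\"ahler metric if and only if the data $(\g,P,V,\Delta_1,\dots,\Delta_k)$ are uniformly K-stable.
\end{itheorem}

For $k=0$ this is the criterion of \cite{Jub} over a curve. Degenerations of $X$ may involve any number of smooth fibers, and the main point is that these can be ignored.

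\begin{icorollary}\label{cor1}
For fixed data $(\g,P,V,\Delta_1,\dots,\Delta_k)$, the existence of an extremal metric is independent of the complex structure of $C$ and of the distinct points of $C$ over which the singular fibers lie.
\end{icorollary}

Like Donaldson's condition, (2) involves an infinite-dimensional cone of functions. Our main application is a situation where it can be verified completely.

\begin{itheorem}\label{thm3}
Suppose that $\g\geq1$ and that the general fiber of $\pi$ is $\PP^r$. Assume one of the following:
\begin{enumerate}
\item $n=3$ and all fibers are reduced;
\item $n\geq4$, $X$ is the blow-up of a split bundle $\PP(L_0\oplus\dots\oplus L_r)$ at fixed points lying in distinct fibers, and the lines in the exceptional divisors have $\alpha$-area at most $\frac{n-2}{2n}$ times that of a line in the general fiber.
\end{enumerate}
Then $\alpha$ contains a scalar-flat K\"ahler metric if and only if $c_1(X)\cdot\alpha^{n-1}=0$ and the Futaki invariant of $\alpha$ vanishes on the Lie algebra of $\T$. The analogue of case $(1)$ for $n=4$ is false.
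\end{itheorem}

Case (1) includes the blow-ups of $\PP(L_0\oplus L_1\oplus L_2)$ along any number of invariant points and lines in distinct fibers, with exceptional divisors of any size. We do not know whether the bound in (2) is necessary.

We follow the variational method of \cite{BBJ,Li}. If there is no extremal metric, there is a destabilizing geodesic ray. By Kiselman's minimum principle \cite{Kis}, it reduces to a family of rays on $C$ indexed by $P$. The Lelong numbers of their test curves, in the sense of Ross--Witt Nystr\"om \cite{RWN}, are convex functions. We then absorb the contribution of the smooth fibers into one function on $P$, whose convexity follows from the Brunn--Minkowski inequality and its coconvex counterpart \cite{KT}.

\subsection{Outline of the paper}
Section \ref{s2} collects the analytic results that we use. Section \ref{s3} describes $X$ and the reduced potentials, and Section \ref{s4} expresses the Mabuchi energy through them. The two implications of Theorem \ref{thm2} are proved in Sections \ref{s5} and \ref{s6}. Theorems \ref{thm1} and \ref{thm3} are proved in Section \ref{s7}.

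\section{An analytic criterion}\label{s2}

We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and Ricci forms represent $c_1(X)$. Scalar curvatures refer to the class $2\pi\alpha$, so that $\ell=4$ for $\PP^1$ with a class of degree one. Fix a $\T$-invariant K\"ahler form $\omega_0\in\alpha$. All potentials are $\T$-invariant. We write $\omega_\varphi=\omega_0+dd^c\varphi$ and $\MA(\varphi)=\omega_\varphi^n/n!$, and $m_\varphi:X\to P$ is the moment map. The letter $A$ denotes constants which may change from line to line.

For a smooth function $w$ on $P$ and a closed $(1,1)$-current $\eta$, let $E_w$ and $E^\eta$ be the functionals on K\"ahler potentials which vanish at $0$ and satisfy
\[
dE_w(\dot\varphi)=\int_X\dot\varphi\,w(m_\varphi)\MA(\varphi),\qquad dE^\eta(\dot\varphi)=\int_X\dot\varphi\,\eta\wedge\frac{\omega_\varphi^{n-1}}{(n-1)!}.
\]
We put $E=E_1$. By the Chen--Tian formula, the relative Mabuchi energy is a positive multiple of
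\[
\M=2H+R,\qquad H(\varphi)=\int_X\log\frac{\omega_\varphi^n}{\omega_0^n}\,\MA(\varphi),\qquad R=E_\ell-2E^{\mathrm{Ric}(\omega_0)}.
\]
It is invariant under $\TC$ and under the addition of constants. Let $(\mathcal E^1,d_1)$ be the space of invariant potentials of finite energy \cite{Dar}.

\begin{theorem}\label{known}
\begin{enumerate}
\item \cite{CC,He,AJL,DJL} The class $\alpha$ contains an extremal metric if and only if there are $\delta,A>0$ such that $\M(\varphi)\geq\delta\inf_{\gamma\in\TC}d_1(0,\gamma\cdot\varphi)-A$ on $\{E=0\}$.
\item \cite{BDL}, \cite[Section 6]{AJL} The functionals $E_w$ and $R$ extend continuously to $\mathcal E^1$. The resulting extension of $\M$ is lower semicontinuous and convex along geodesics. Every $\varphi\in\mathcal E^1$ is a limit of K\"ahler potentials $\varphi_j$ with $\M(\varphi_j)\to\M(\varphi)$.
\item \cite{BBEGZ} Bounded subsets of $\mathcal E^1$ on which $H$ is bounded are relatively compact.
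\item \cite[Section 1]{BBJ} On any compact K\"ahler manifold, $E$ is convex along psh paths of finite energy, and is affine exactly along geodesics.
\end{enumerate}
\end{theorem}

We also use the standard bound $|R(\varphi)|+|\sup\varphi|\leq A(1+d_1(0,\varphi))$.

\begin{lemma}\label{ray}
If $\alpha$ contains no extremal metric, there is a geodesic ray $\varphi_t\leq0$ in $\mathcal E^1$ with $\varphi_0=0$ and $\M(\varphi_t)\leq0$, such that $\omega_{\varphi_t}$ does not stay in the $\TC$-orbit of $\omega_0$.
\end{lemma}

\begin{proof}
Choose $\varphi^j\in\{E=0\}$ with $t_j:=d_1(0,\varphi^j)\leq\inf_\gamma d_1(0,\gamma\cdot\varphi^j)+1$ and $\M(\varphi^j)\leq t_j/j-j$. Then $t_j\to\infty$, and $\M\leq t/j$ at time $t$ on the unit speed geodesic from $0$ to $\varphi^j$. By (3), a subsequence of these geodesics converges to a ray. Along it $\M\leq0$ and $\inf_\gamma d_1(0,\gamma\cdot\varphi_t)\geq t-1$. We finally subtract a multiple of $t$.
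\end{proof}

Fix an area form $\rho$ of mass one on $C$. The energy of a $V\rho$-subharmonic function $\theta$ is
\[
E(\theta)=V\int_C\theta\rho-\frac12\int_Cd\theta\wedge d^c\theta .
\]
For $V>0$, it is upper semicontinuous in $L^1$ and strictly increasing where it is finite.

\begin{lemma}\label{slope}
Let $\theta_t$ be a geodesic ray of $V\rho$-subharmonic functions of finite energy, with $\theta_0$ bounded. Put $f=-\lim t^{-1}\sup\theta_t$ and $\theta^\tau=\inf_{t>0}(\theta_t+t\tau)$. For $\tau>f$, let $\mu(\tau)$ be the mass of $V\rho+dd^c\theta^\tau$ on $\{\theta^\tau=-\infty\}$. Then
\[
E(\theta_t)=E(\theta_0)-t\Big(fV+\int_f^\infty\mu(\tau)\,d\tau\Big).
\]
\end{lemma}

\begin{proof}
For $\theta_0=0$ this is \cite[Theorem 3.7]{DX}. In general, let $c=\sup|\theta_0|$. By the comparison principle, the geodesics from $0$ to $\theta_T+c$ decrease, as $T\to\infty$, to a ray which differs from $\theta_t$ by at most $c$. This bounded change affects neither $f$, nor $\mu$, nor the slope of $E$.
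\end{proof}

\section{Toric fibrations with singular fibers}\label{s3}

\subsection{Invariant divisors}
Holomorphic vector fields with zeros annihilate holomorphic forms \cite{CL}. Since the general $\TC$-orbit has codimension one, we get $h^{2,0}(X)=0$, so $X$ is projective. We recall its structure from \cite{KKMS,PS,IS1}.

There are a non-empty finite set $\Sigma\subset C$ and an invariant affine open set
\[
X^0=C^0\times\TC,\qquad C^0=C\setminus\Sigma .
\]
We write $(x,\zeta)$ for its points and put $\xi=\log|\zeta|^2\in\R^r$. The components $D$ of $X\setminus X^0$ are of two kinds, according to the order along $D$ of the functions $F\zeta^p$, with $F\in\mathbb C(C)^*$ and $p\in\mathbb Z^r$.
\begin{itemize}
\item $D$ is \emph{horizontal} if this order is $\langle p,n_D\rangle$, with $n_D$ primitive. Near a general point of $D$, the manifold $X$ is the partial toric compactification of $X^0$ given by $n_D$.
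\item $D$ is \emph{vertical} over $y$ if this order is $m_D(\ord_yF+\langle p,v_D\rangle)$, where $v_D\in\mathbb Q^r$ has denominator $m_D$. If $x$ is a local coordinate at $y$, the map
\begin{equation}\label{chart}
(q,\zeta')\longmapsto(x,\zeta)=(q^{m_D},\,q^{m_Dv_D}\zeta')
\end{equation}
extends across $q=0$ to an unramified cover, of degree $m_D$, of a neighborhood of the open orbit of $D$.
\end{itemize}
We enlarge $\Sigma$ so that all these vertical divisors lie over $\Sigma$. We also require $\Sigma$ to contain the zeros and poles of a fixed meromorphic $1$-form $\beta$ on $C$, and those of functions $F_j$ such that the $F_j\zeta^{p_j}$ embed $X$ in a projective space. The singular fibers lie over points $y_1,\dots,y_k\in\Sigma$.

\begin{remark}\label{toric}
We cannot have $\g=k=0$. Indeed, after multiplying the coordinates $\zeta$ by rational functions on $\PP^1$, we would have $v_D=0$ except over $\infty$. An ample divisor supported on the horizontal divisors and on $\pi^*\infty$ would then have a section ring spanned by monomials $x^j\zeta^p$, and $X$ would be toric.
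\end{remark}

\subsection{The polytope}
Write $\alpha=\sum c_D[D]$, with $c_D\in\R$ and $D\subset X\setminus X^0$. Then $\omega_0=\sum c_D[D]+dd^c\Phi_0$ for an invariant function $\Phi_0(x,\xi)$. Set
\[
\Psi_y(p)=\min_{D\text{ over }y}\Big(\frac{c_D}{m_D}+\langle p,v_D\rangle\Big)\quad(y\in\Sigma),\qquad V=\sum_{y\in\Sigma}\Psi_y,
\]
and $\Psi_x=0$ for $x\in C^0$. Let $Q\subset\R^r\times\R^\Sigma$ be the set of $(p,z)$ such that
\[
c_D+\langle p,n_D\rangle\geq0\ \ (D\text{ horizontal}),\qquad z_y\geq-\Psi_y(p),\qquad\sum z_y\leq0 .
\]
For $x\in C$, fix a Green function $G_x\leq0$ with $dd^cG_x=\delta_x-\rho$. We put
\[
h_{p,z}=\langle p,\xi\rangle+\sum_{y\in\Sigma}z_yG_y .
\]

\begin{lemma}\label{Q}
The polyhedron $Q$ is compact, and $\Phi_0-\max_Qh_{p,z}$ is bounded on $X^0$.
\end{lemma}

\begin{proof}
For $(p,z)\in Q$, the inequalities defining $Q$ say that $h_{p,z}-\Phi_0$ is $\omega_0$-psh on $X^0$ and bounded above near a general point of each $D$. It thus extends to an $\omega_0$-psh function on $X$. In the same way, if $(p,z)$ is a recession direction of $Q$, then $h_{p,z}$ is psh on $X$, hence constant, and $(p,z)=0$. So $Q$ is compact. Considering its vertices, we get $\max_Qh_{p,z}\leq\Phi_0+A$.

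If $\sum c_DD$ is integral and very ample, then $\Phi_0=\max\log|F\zeta^p|^2+O(1)$, where $F\zeta^p$ runs over a basis of sections. Such an $F$ is regular on $C^0$. With $z_y=\ord_yF$, we therefore have $(p,z)\in Q$ and $\log|F\zeta^p|^2\leq h_{p,z}+A$. This gives the reverse inequality. In general $\sum c_DD$ is a positive combination of such divisors, and $Q$ contains the corresponding Minkowski sum.
\end{proof}

The moment map is $\partial_\xi\Phi_0$, so $P$ is the projection of $Q$ to $\R^r$. We denote its interior by $P^0$.

The forms $dh_{p,z}$ and $dd^ch_{p,z}$ are bounded for the metric $\omega_{\mathrm{cyl}}=e^{-\sum_\Sigma G_y}\rho+\sum i\,d\zeta_j\wedge d\bar\zeta_j/|\zeta_j|^2$ on $X^0$. Hence, for finitely many $(p_j,z_j)$,
\begin{equation}\label{cyl}
dd^c\log\sum_j\exp(h_{p_j,z_j}+\kappa_j)\leq A\,\omega_{\mathrm{cyl}},
\end{equation}
with $A$ independent of the constants $\kappa_j$. By our choice of $\Sigma$ this applies to a Fubini--Study form, so that $\omega_0\leq A\,\omega_{\mathrm{cyl}}$.

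\subsection{Reduced potentials}
Let $\varphi$ be $\omega_0$-psh and let $\Phi=\Phi_0+\varphi$. For $p\in P$ we define
\[
\psi_p(x)=\inf_\xi\big(\Phi(x,\xi)-\langle p,\xi\rangle\big),\qquad\theta_p=\psi_p+\sum_{y\in\Sigma}\Psi_y(p)G_y,\qquad\bar\theta_p=\int_C\theta_p\,\rho .
\]
The function $\psi_p$ is concave in $p$. By \cite{Kis}, it is subharmonic on $C^0$ or identically $-\infty$. For $\varphi=0$ we write $\theta^0_p$, and Lemma \ref{Q} shows that $|\theta^0_p|\leq A$ uniformly in $p$. As $\theta_p\leq\theta_p^0+\sup\varphi$, the function $\theta_p$ extends to a $V(p)\rho$-subharmonic function on $C$. In particular $\theta_p\leq\bar\theta_p+A$. The construction commutes with decreasing limits. Acting on $\varphi$ by $\TC$ and by constants adds to $\theta_p$ an arbitrary affine function of $p$.

From now on, integrals over $\partial P$ are taken over the facets on which $V\not\equiv0$.

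\begin{lemma}\label{energies}
Let $\varphi$ be a K\"ahler potential.
\begin{enumerate}
\item The push-forward of $\MA(\varphi)$ by $(\pi,m_\varphi)$ is $(V\rho+dd^c\theta_p)\,dp$, and
\begin{equation}\label{Ew}
E_w(\varphi)=\int_Pw\,\big(E(\theta_p)-E(\theta_p^0)\big)\,dp .
\end{equation}
\item We have $\sum_{D\text{ horizontal}}E^{[D]}(\varphi)=\int_{\partial P}\big(E(\theta_p)-E(\theta^0_p)\big)\,d\sigma$.
\item If $D$ is vertical over $y$, its moment image $P_D$ is the set of $p\in P$ at which $D$ realizes the minimum defining $\Psi_y$, and
\[
E^{[D]}(\varphi)=\frac1{m_D}\int_{P_D}\big(\theta_p(y)-\theta^0_p(y)\big)\,dp .
\]
\end{enumerate}
Formula \eqref{Ew} holds for all $\varphi\in\mathcal E^1$.
\end{lemma}

\begin{proof}
(1) For $p\in P^0$, the infimum is attained where $\partial_\xi\Phi=p$. There $dd^c\psi_p$ is the Schur complement of the block $\partial^2_\xi\Phi$ in $dd^c\Phi$, which gives the first claim. The variation of $\theta_p$ is the value of $\dot\varphi$ at that point, and \eqref{Ew} follows. It extends to $\mathcal E^1$ by decreasing approximation.

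(2) Choose coordinates with $n_D=(1,0,\dots,0)$. Over a general $x$, the function $\Phi+c_D\xi_1$ is smooth across $\zeta_1=0$ and nondecreasing in $\xi_1$. So, for $p_1=-c_D$, the function $\psi_p$ is the Legendre transform of a potential of $\omega_\varphi|_D$. It follows that $P\cap\{p_1=-c_D\}$ is a facet, and the computation in (1) applies to $D$. By the definition of $Q$, every facet on which $V\not\equiv0$ arises in this way.

(3) In the chart \eqref{chart} we have $\Phi=\Phi'(q,\xi')-c_D\log|q|^2$, with $\Phi'$ smooth and strictly psh. Hence
\[
\psi_p(x)=\inf_{\xi'}\big(\Phi'(q,\xi')-\langle p,\xi'\rangle\big)-\Big(\frac{c_D}{m_D}+\langle p,v_D\rangle\Big)\log|x|^2 .
\]
We compare with $\psi_p=-\Psi_y(p)\log|x|^2+O(1)$. If $p$ is interior to $P_D$, the infimum is smooth near $q=0$, so $D$ realizes the minimum. Conversely, if $D$ realizes the minimum, then $\Phi'(0,\xi')-\langle p,\xi'\rangle$ is bounded below, so $p\in P_D$. Finally, $\omega_\varphi^r/r!$ on $D$ pushes forward to $dp/m_D$, and the variation of $\theta_p(y)$ is the value of $\dot\varphi$ at the points of $D$ with moment $p$.
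\end{proof}

\begin{lemma}\label{chi}
If $V(p_0)=0$ for some $p_0\in P$, then $\g=0$ and $\chi>0$ almost everywhere near $p_0$. In particular $V$ has a positive lower bound on $\{\chi\leq0\}$.
\end{lemma}

\begin{proof}
The $\R$-divisor $\sum c_DD+\langle p_0,\mathrm{div}\,\zeta\rangle-\sum_y\Psi_y(p_0)\pi^*y$ is effective and represents $\alpha$. Its complement $U$ is therefore affine. A vertical divisor $D$ meets $U$ exactly when $p_0\in P_D$. There is such a divisor over each point of $C$, so the invariant regular functions on $U$ are constant. By Luna's slice theorem \cite{Lun}, $U$ is a homogeneous vector bundle over a $\TC$-orbit. It is thus toric, for a torus containing $\TC$. Hence $C=\PP^1$, and the multiple components meeting $U$ lie over at most two points.
\end{proof}

\section{The Mabuchi energy in terms of reduced potentials}\label{s4}

For a finite set $S$ with $\Sigma\subset S\subset C$, let $\mu_S$ be the product of $e^{-\sum_SG_x}\rho$ with a Haar measure of $\TC$. We put $\Gamma_S=\log(\mu_S/\MA(0))$ and
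\[
\LL_S(\varphi)=-2\int_{\partial P}E(\theta_p)\,d\sigma+\int_P\ell\,E(\theta_p)\,dp+2\int_P\Big(-\chi\bar\theta_p+\sum_{x\in S}\frac{\bar\theta_p-\theta_p(x)}{m_x}\Big)dp .
\]
For $\varphi\in\mathcal E^1$ this is well defined in $(-\infty,+\infty]$. Indeed, $E(\theta_p)$ is integrable on $P$ by \eqref{Ew}. On $\{\chi\leq0\}$, Lemma \ref{chi} and the inequality $E(\theta_p)\leq V\bar\theta_p$ give
\begin{equation}\label{dom}
|\bar\theta_p|\leq A(1+|E(\theta_p)|).
\end{equation}
All the remaining integrands are bounded below. The constants depend only on an upper bound for $\varphi$.

\begin{prop}\label{formula}
Uniformly over all K\"ahler potentials,
\[
2\int_X\Gamma_S\,\MA(\varphi)+R(\varphi)=\LL_S(\varphi)+O(1).
\]
\end{prop}

\begin{proof}
Let $k_x=\ord_x\beta$ and $\Omega=\beta\wedge\bigwedge_jd\zeta_j/\zeta_j$. This form has a simple pole along each horizontal divisor. By \eqref{chart}, it has order $m_D(k_y+1)-1$ along a vertical divisor over $y$. The function $\Gamma=\log(|\Omega|^2/\MA(0))$ satisfies $dd^c\Gamma=[\mathrm{div}\,\Omega]+\mathrm{Ric}(\omega_0)$. Comparing variations, and then using Lemma \ref{energies}, we get
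\begin{align*}
\int_X\Gamma\,\MA(\varphi)-E^{\mathrm{Ric}(\omega_0)}(\varphi)&=E^{[\mathrm{div}\,\Omega]}(\varphi)+O(1)\\
&=-\int_{\partial P}E(\theta_p)\,d\sigma+\sum_{x\in S}\int_P\Big(k_x+1-\frac1{m_x}\Big)\theta_p(x)\,dp+O(1).
\end{align*}
Moreover $\Gamma_S=\Gamma-\sum_S(k_x+1)G_x+O(1)$, and Lemma \ref{energies}(1) gives
\[
\int_XG_x\,\MA(\varphi)=\int_P\big(\theta_p(x)-\bar\theta_p\big)\,dp+O(1).
\]
We conclude using $\sum k_x=2\g-2$ and \eqref{Ew}.
\end{proof}

Thus $\M-\LL_S=2\int\log(\MA(\varphi)/\mu_S)\,\MA(\varphi)+O(1)$, and this integral is invariant under $\TC$. Adding an affine function $a(p)$ to $\theta_p$ changes $\LL_S$ by $-\F_P(a)$. The invariance of $\M$ therefore gives $\F_P(a)=0$, as stated in the introduction.

\begin{prop}\label{lower}
For each $S$ and each $\varepsilon>0$ there is $A$ such that
\[
\LL_S(\varphi)\leq\varepsilon\,d_1(0,\varphi)+A
\]
for all $\varphi\in\mathcal E^1$ with $\varphi\leq0$ and $\M(\varphi)\leq0$.
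\end{prop}

\begin{proof}
Let $N=|\xi|-\sum_SG_x$. The measure $e^{-\varepsilon N}\mu_S$ is finite. So is $e^{\delta N}\MA(0)$ for some $\delta>0$, because $N$ has logarithmic growth along a divisor. For a K\"ahler potential $\varphi$, Jensen's inequality then gives
\[
H(\varphi)\geq\int_X(\Gamma_S-\varepsilon N)\MA(\varphi)-A,\qquad H(\varphi)\geq\delta\int_XN\,\MA(\varphi)-A .
\]
By Proposition \ref{formula} we obtain $\LL_S\leq\M+2\varepsilon\delta^{-1}H+A$ on K\"ahler potentials.

Now let $\varphi$ be as in the statement, and take $\varphi_j\to\varphi$ as in Theorem \ref{known}(2). Then $H(\varphi_j)\to H(\varphi)\leq|R(\varphi)|/2$. As $\varepsilon$ is arbitrary, it suffices to prove $\LL_S(\varphi)\leq\liminf\LL_S(\varphi_j)$ along a subsequence.

The potentials $(\sup_{i\geq j}\varphi_i)^*$ dominate $\varphi_j$ and decrease to $\varphi$. Hence $\limsup\theta_{j,p}(x)\leq\theta_p(x)$ and $\limsup E(\theta_{j,p})\leq E(\theta_p)$ for all $p$ and $x$. Applying \eqref{Ew} to both sequences, we see that $E(\theta_{j,p})\to E(\theta_p)$ in $L^1(P)$, hence almost everywhere along a subsequence. At such a point $p$, any $L^1$-limit of $\theta_{j,p}$ lies below $\theta_p$ and has at least the same energy, so it equals $\theta_p$. Thus $\bar\theta_{j,p}\to\bar\theta_p$ almost everywhere. By \eqref{dom}, the convergence also holds in $L^1(\{\chi\leq0\})$. Fatou's lemma applies to the remaining terms.
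\end{proof}

\section{Uniform K-stability}\label{s5}

\subsection{The Donaldson--Futaki invariant}
The polyhedron of the $i$-th singular fiber is
\[
\Delta_i=\{(p,z)\in P\times\R\ :\ z\geq-\Psi_{y_i}(p)\}.
\]
A change of trivialization alters it by an integral shear and a translation, which affects nothing below. For a function $u_i$ on $\Delta_i$, let $\nu_i(p,\tau)$ be the length of $\{z:u_i(p,z)>\tau\}$.

\begin{define}\label{def-stable}
A \emph{test tuple} $\uu=(f,u_1,\dots,u_k)$ consists of convex piecewise linear functions, $f$ on $P$ and $u_i$ on $\Delta_i$, such that
\[
u_i(p,z)\geq f(p)\qquad\text{and}\qquad\sum_i\nu_i(p,f(p))\leq V(p)\qquad\text{for all }p\in P .
\]
We set
\begin{align*}
\F(\uu)&=\F_P(f)+\sum_i\Big(2\int_{\partial\Delta_i}(u_i-f)\,d\sigma-\int_{\Delta_i}\ell\,(u_i-f)\,dp\,dz\Big),\\
\|\uu\|&=\|f\|+\sum_i\int_{\Delta_i}(u_i-f)\,dp\,dz .
\end{align*}
The data $(\g,P,V,\Delta_1,\dots,\Delta_k)$ are \emph{uniformly K-stable} if there is $\lambda>0$ such that $\F(\uu)\geq\lambda\|\uu\|$ for all test tuples.
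\end{define}

Each $u_i$ is nonincreasing in $z$ and equals $f$ for large $z$. Put
\[
b_i(p)=u_i(p,-\Psi_{y_i}(p)),\qquad e_\uu=fV+\sum_i\int(u_i-f)\,dz=fV+\sum_i\int_f^\infty\nu_i\,d\tau .
\]
These functions are continuous on $P$. On the lower boundary of $\Delta_i$ we have $d\sigma=dp/m_{y_i}$, so that
\begin{equation}\label{Fe}
\F(\uu)=2\int_{\partial P}e_\uu\,d\sigma-\int_P\ell\,e_\uu\,dp+2\int_P\Big(\chi f+\sum_i\frac{b_i-f}{m_{y_i}}\Big)dp .
\end{equation}

\subsection{Existence implies stability}

\begin{prop}\label{necessary}
If $\alpha$ contains an extremal metric, the data are uniformly K-stable.
\end{prop}

\begin{proof}
Given $\uu$, let $(p_j,z_j,\tau_j)$ be the vertices of the polyhedron
\[
\{(p,z,\tau)\in Q\times\R\ :\ \tau\geq f(p),\ \ \tau\geq u_i(p,z_{y_i})\text{ for all }i\}.
\]
For $t\geq0$, put $\varphi_t=\log\sum_j\exp(h_{p_j,z_j}-t\tau_j)-\Phi_0$. By Lemma \ref{Q}, this is a bounded $\omega_0$-psh function. All error terms below are uniform in $t$ and $p$.

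By \eqref{cyl} we have $\MA(\varphi_t)\leq A\mu_\Sigma$, so $H(\varphi_t)\leq\int\Gamma_\Sigma\MA(\varphi_t)+A$. Let K\"ahler potentials decrease to $\varphi_t$. Their Monge--Amp\`ere measures converge weakly to $\MA(\varphi_t)$, which is carried by $X^0$. The function $\Gamma_\Sigma$ is continuous on $X^0$, and bounded below since $\omega_0\leq A\omega_{\mathrm{cyl}}$. So its integral is lower semicontinuous along this sequence, and Proposition \ref{formula} gives
\begin{equation}\label{upper}
\M(\varphi_t)\leq\LL_\Sigma(\varphi_t)+A .
\end{equation}

By Legendre duality, the reduced potentials of $\varphi_t$ are
\[
\theta_p=\max_{\tau\geq f(p)}\Big(\sum_i\nu_i(p,\tau)G_{y_i}-t\tau\Big)+O(1).
\]
Up to $O(1)$, we thus have $\bar\theta_p=-tf$ and $\theta_p(y_i)=-tb_i$, while $\theta_p(y)=-tf$ at the other points of $\Sigma$.

To compute the energy, choose disjoint coordinate unit discs around the $y_i$. In the maximum above, replace $G_{y_i}$ by $s=\log|x|^2$ on the $i$-th disc and by $0$ outside it. The resulting function differs from $\theta_p$ by $O(1)$, and its Laplacian has bounded total variation. So its Dirichlet integral differs from that of $\theta_p$ by $O(1)$. It is constant outside the discs. On the $i$-th disc it equals $K(s)=\max_{\nu\geq0}(\nu s-tu(\nu))$, where $u(\nu)=u_i(p,\nu-\Psi_{y_i}(p))$, and
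\[
\frac12\int_{-\infty}^0K'(s)^2\,ds=-t\int_0^\infty\nu\,u'(\nu)\,d\nu=t\int_0^\infty(u-f)\,d\nu .
\]
Therefore $E(\theta_p)=-te_\uu(p)+O(1)$. By \eqref{Fe} and \eqref{upper}, we get $\M(\varphi_t)\leq t\F(\uu)+A$.

Now let $\varphi'$ be obtained from $\varphi_t$ by the action of $\TC$ and a constant, with $E(\varphi')=0$. Its reduced potentials are $\theta_p+a(p)$, with $a$ affine. Then $a':=(a-\sup\varphi'-A)/t\leq f$, and \eqref{Ew} gives
\[
\sup\varphi'\int_PV\,dp=t\int_P(e_\uu-a'V)\,dp+O(1)\geq t\|\uu\|-A .
\]
The inequality of Theorem \ref{known}(1) extends to $\mathcal E^1$ by Theorem \ref{known}(2). It yields $\M(\varphi_t)\geq\lambda t\|\uu\|-A$, with $\lambda>0$ independent of $\uu$. We let $t\to\infty$.
\end{proof}

\section{Stability implies existence}\label{s6}

\subsection{An averaging lemma}
The next lemma is what removes the smooth fibers.

\begin{lemma}\label{average}
Let $f$ be a finite convex function on $P^0$, and let $O=\{(p,\tau):\tau>f(p)\}$. Let $W>0$ be concave on $O$ and nondecreasing in $\tau$. Let $\nu$ be convex on $O$, with $0\leq\nu\leq W$ and $\nu(p,\tau)=0$ for $\tau>s(p)$, where $f\leq s<\infty$. Define $\tilde f\geq f$ by
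\[
\int_{f(p)}^{\tilde f(p)}W(p,\tau)\,d\tau=\int_{f(p)}^\infty\nu(p,\tau)\,d\tau .
\]
Then $\tilde f$ is convex and $2(\tilde f-f)\leq s-f$. If equality holds at a point $p$ with $s(p)>f(p)$, then $W(p,\tau)=\nu(p,f(p)^+)$ for $f(p)<\tau\leq\tilde f(p)$.
\end{lemma}

\begin{proof}
For $(p,\sigma)\in O$ put
\[
I(p,\sigma)=\int_{f(p)}^\sigma(W-\nu)\,d\tau,\qquad J(p,\sigma)=\int_\sigma^\infty\nu\,d\tau .
\]
The number $I(p,\sigma)$ is the area of a planar slice of the convex set
\[
\{(p,\sigma,\tau,z):f(p)<\tau\leq\sigma,\ \nu(p,\tau)\leq z\leq W(p,\tau)\}.
\]
By the Brunn--Minkowski inequality, $\sqrt I$ is concave.

On the other hand $\sqrt J$ is convex. This is a case of the coconvex Brunn--Minkowski inequality \cite{KT}, which we check directly. Let $(p,\sigma)=\sum_{j=0,1}\lambda_j(p_j,\sigma_j)$ be a convex combination, let $a_0,a_1>0$, and let $a=\sum\lambda_ja_j$. Integrating the inequality $\nu(p,\sigma+av)\leq\sum\lambda_j\nu(p_j,\sigma_j+a_jv)$ over $v>0$ gives
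\[
J(p,\sigma)/a\leq\sum\lambda_jJ(p_j,\sigma_j)/a_j .
\]
We let $a_j\to\sqrt{J(p_j,\sigma_j)}$.

It follows that $\{(p,\sigma)\in O:\sigma\geq\tilde f(p)\}=\{\sqrt I\geq\sqrt J\}$ is convex, and so $\tilde f$ is convex. Finally, $\nu$ is convex and nonincreasing in $\tau$, so
\[
W(f^+)(\tilde f-f)\leq\int_f^{\tilde f}W=\int_f^\infty\nu\leq\tfrac12\nu(f^+)(s-f)\leq\tfrac12W(f^+)(s-f).
\]
This gives the remaining claims when $W(f^+)>0$. If $W(f^+)=0$, then $\nu(p,\cdot)=0$ and $\tilde f(p)=f(p)$.
\end{proof}

\subsection{The convex functions attached to a ray}
Suppose that $\alpha$ contains no extremal metric. Let $\varphi_t$ be the ray of Lemma \ref{ray}, with reduced potentials $\theta_{p,t}$. By \cite{Kis}, $t\mapsto\theta_{p,t}$ is a psh path. It lies below $\theta_p^0$, so it is convex and nonincreasing in $t$ at each point of $C$.

For almost every $p$, the function $t\mapsto E(\theta_{p,t})$ is finite and convex on $[0,\infty)$. By \eqref{Ew}, its integral over $P$ is affine. Hence, for almost every $p$,
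\begin{equation}\label{e}
E(\theta_{p,t})=E(\theta_p^0)-t\,e(p)\quad\text{for all }t,
\end{equation}
where $0\leq e\in L^1(P)$. For such $p$, the path $\theta_{p,t}$ is a geodesic ray starting at $\theta^0_p$.

For $p\in P^0$ and $x\in C$ we define
\[
f(p)=-\lim_{t\to\infty}\frac{\bar\theta_{p,t}}t,\qquad s_x(p)=-\lim_{t\to\infty}\frac{\theta_{p,t}(x)}t\in[f(p),+\infty].
\]
Since $\psi_p$ is concave in $p$, the function $f$ is convex. So is $s_x$ for $x\notin\{y_1,\dots,y_k\}$, because $\Psi_x$ is then affine. As $0\leq f\leq e/V$ almost everywhere, $f$ is finite on $P^0$.

\begin{lemma}\label{ineq}
There is a countable set $Z\subset C$ such that $s_x=f$ on $P^0$ for $x\notin Z$. The functions $f$ and
\[
\Lambda=\chi f+\sum_{x\in Z}\frac{s_x-f}{m_x}
\]
are integrable. For every continuous function $e'$ on $P$ with $e'\leq e$ almost everywhere,
\begin{equation}\label{star}
2\int_{\partial P}e'\,d\sigma-\int_P\ell\,e\,dp+2\int_P\Lambda\,dp\leq0 .
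\end{equation}
\end{lemma}

\begin{proof}
Call a point of $P^0$ good if \eqref{e} and $e'\leq e$ hold there. For almost every $p\in\partial P$, almost every point of the segment from $p$ to a fixed interior point is good. Choose a good point $q$ on this segment such that all $\Psi_y$ are affine on $[p,q]$. With $p_\epsilon=(1-\epsilon)p+\epsilon q$, concavity gives
\[
\theta_{p_\epsilon,t}\geq(1-\epsilon)\theta_{p,t}+\epsilon\,\theta_{q,t}.
\]
If $\theta_{p,t}$ has finite energy, the energy of the right-hand side tends to $E(\theta_{p,t})$ as $\epsilon\to0$. Taking $p_\epsilon$ good, we obtain in all cases
\[
-E(\theta_{p,t})\geq t\,e'(p)-A\qquad\text{for almost every }p\in\partial P .
\]

By Proposition \ref{lower}, $\limsup\LL_S(\varphi_t)/t\leq0$. We pass to the limit using the bound just obtained, formula \eqref{e}, dominated convergence on $\{\chi\leq0\}$ by \eqref{dom}, and Fatou's lemma for the other terms. This gives \eqref{star}, with the sum in $\Lambda$ taken over an arbitrary finite set $S\supset\Sigma$.

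Take $e'=0$. Since $\chi$ has finitely many values, $f$ is integrable on $\{\chi>0\}$, hence on $P$, and $\sum_{x\in C}\int_P(s_x-f)\,dp<\infty$. So, for $x$ outside a countable set $Z\supset\Sigma$, we have $s_x=f$ almost everywhere, hence on $P^0$ by convexity. We conclude by letting $S$ increase to $Z$.
\end{proof}

For $(p,\tau)\in O=\{\tau>f(p)\}$, let $\theta_p^\tau=\inf_{t>0}(\theta_{p,t}+t\tau)$. This function is $V(p)\rho$-subharmonic, and it is finite at $x$ when $\tau>s_x(p)$. Its polar set is therefore contained in $Z$. Let $\nu_x(p,\tau)$ be the mass of $V\rho+dd^c\theta_p^\tau$ at $x$. Lemma \ref{slope} gives
\begin{equation}\label{eLelong}
e=fV+\int_f^\infty\sum_{x\in Z}\nu_x\,d\tau\qquad\text{almost everywhere.}
\end{equation}
The functions $\nu_x$ are nonincreasing in $\tau$, vanish for $\tau>s_x$, and satisfy $\sum\nu_x\leq V$. Moreover $\nu_x-\Psi_x$ is the coefficient of $G_x$, near $x$, in
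\[
\inf_{\xi,\,t>0}\big(\Phi_0+\varphi_t-\langle p,\xi\rangle+t\tau\big).
\]
This infimum is concave in $(p,\tau)$ and $G_x$ tends to $-\infty$ at $x$. Hence $\nu_x-\Psi_x$ is convex on $O$.

We now separate the singular fibers from the others, and put
\[
W=V-\sum_i\nu_{y_i},\qquad\nu=\sum_{x\neq y_1,\dots,y_k}\nu_x,\qquad s=\sup_{x\neq y_1,\dots,y_k}s_x .
\]
The function $V-\sum_i\Psi_{y_i}$ is affine, so $W$ is concave. It is nonnegative and not identically zero, hence positive on $O$. The functions $\nu$ and $s$ are convex, and $s$ is integrable, hence finite on $P^0$. Lemma \ref{average} thus provides a convex integrable function $\tilde f$, and \eqref{eLelong} becomes
\begin{equation}\label{etilde}
e=\tilde fV+\sum_i\int_{\tilde f}^\infty\nu_{y_i}\,d\tau .
\end{equation}
Setting $\tilde\Lambda=\chi\tilde f+\sum_i(s_{y_i}-\tilde f)_+/m_{y_i}$, we also have
\begin{equation}\label{gain}
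\Lambda-\tilde\Lambda\geq\big(s+f-2\tilde f\big)+(2-\chi)(\tilde f-f),
\end{equation}
and both terms on the right are nonnegative.

\subsection{End of the proof of Theorem \ref{thm2}}
Assume in addition that the data are uniformly K-stable. We derive a contradiction.

\emph{Construction of test tuples.} On the interior of $\Delta_i$, define
\[
u_i(p,z)=\inf\{\tau>\tilde f(p)\ :\ \nu_{y_i}(p,\tau)-\Psi_{y_i}(p)\leq z\}.
\]
This function is convex and nonincreasing in $z$, and $\tilde f\leq u_i\leq\max(s_{y_i},\tilde f)$. It is finite almost everywhere, hence everywhere. For $\tau>\tilde f(p)$, the set $\{z:u_i(p,z)>\tau\}$ has length $\nu_{y_i}(p,\tau)$.

Taking maxima of $0$ and of supporting affine functions, we find nonnegative convex piecewise linear functions $\hat f^j\nearrow\tilde f$ and $\hat u_i^j\nearrow u_i$, with $\hat u^j_i$ nonincreasing in $z$. Let $f^j(p)$ be the least $\tau\geq\hat f^j(p)$ for which there are points $(p,z_i)\in\Delta_i$ with
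\[
\hat u^j_i(p,z_i)\leq\tau,\qquad\sum_iz_i\leq V(p)-\sum_i\Psi_{y_i}(p).
\]
The epigraph of $f^j$ is a projection of a polyhedron, so $f^j$ is convex and piecewise linear. Since $W>0$, we have $\hat f^j\leq f^j\leq\tilde f$ on $P^0$. The functions $f^j$ and $\max(\hat u_i^j,f^j)$ form a test tuple $\uu^j$. Its functions $b_i$ are at most $\max(s_{y_i},\tilde f)$. By \eqref{etilde}, we have $e_{\uu^j}\leq e$ and $e_{\uu^j}\to e$ almost everywhere.

We apply \eqref{star} with $e'=e_{\uu^j}$. By \eqref{Fe} and dominated convergence,
\[
\lambda\limsup\|\uu^j\|\leq\limsup\F(\uu^j)\leq-2\int_P(\Lambda-\tilde\Lambda)\,dp\leq0 .
\]
Thus $\|\uu^j\|\to0$, which shows that $\tilde f$ is affine and $e=\tilde fV$. Furthermore both terms in \eqref{gain} vanish almost everywhere. As $s$ and $f$ are convex and their sum $2\tilde f$ is affine, both are affine. The nonnegative affine function $\tilde f-f$ is then either positive on $P^0$ or zero.

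\emph{The case $\tilde f>f$.} Here $\chi=2$ almost everywhere, so $\g=0$ and all fibers are reduced. By \eqref{etilde}, $W=V$ for $\tau>\tilde f$. The equality case of Lemma \ref{average} gives
\[
V(p)=\lim_{\epsilon\to0^+}\nu(p,f(p)+\epsilon),
\]
which is convex in $p$ because $f$ is affine. Since $V$ is the sum of the concave functions $\Psi_y$, each of them is affine on $P$. By Lemma \ref{energies}(3), all fibers are irreducible. So $\g=k=0$, contrary to Remark \ref{toric}.

\emph{The case $\tilde f=f$.} For $x\notin Z$, convexity in $t$ gives $\theta_{p,t}(x)\leq\theta^0_p(x)-tf(p)$. As $e=fV$, the two sides have the same energy for almost every $p$. They are therefore equal for almost every $p$, and by concavity for all $p\in P^0$. Since $f$ is affine, inverting the Legendre transform shows that $\omega_{\varphi_t}$ stays in the $\TC$-orbit of $\omega_0$. This contradicts Lemma \ref{ray}.

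Together with Proposition \ref{necessary}, this proves Theorem \ref{thm2}. The data determine $\chi$ and $\ell$, so Corollary \ref{cor1} follows. \qed

\section{Applications}\label{s7}

\subsection{Proof of Theorem \ref{thm1}}
The implication $(1)\Rightarrow(2)$ is Theorem \ref{thm2} with $u_i=f$. Conversely, let $\uu$ be a test tuple. For fixed $p$, the function $u_i-f$ is convex and nonincreasing, and its support has length at most $V$. Hence $\int(u_i-f)\,dz\leq\frac12V(b_i-f)$. The $i$-th term of $\F(\uu)$ is thus at least
\[
\int_P\Big(\frac2{\bar m}-\frac{\ell_+V}2\Big)(b_i-f)\,dp\geq c\int_{\Delta_i}(u_i-f)\,dp\,dz,
\]
for some $c>0$ independent of $\uu$. So (2) implies uniform K-stability, and Theorem \ref{thm2} applies. \qed

\medskip
In the examples below we use that rational data with $V>0$, where $V-\sum\Psi_{y_i}$ is affine with integral slope, come from a variety with a rational ample class \cite{IS1}. This variety is smooth when $P$ and the $\Delta_i$ are Delzant.

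\begin{remark}\label{chain}
Some bound on $\ell$ is needed in Theorem \ref{thm1}. Take $\g=k=1$, $P=[-1,1]$, $\Psi_{y_1}=-\frac12\sum_{j=1}^8|p-p_j|$ and $V=T+\Psi_{y_1}$, where the $p_j$ are distinct and symmetric about $0$. The singular fiber is a chain of nine curves. For large $T$, the function $\ell$ is a positive constant. Condition (2) holds, because $f(p)\leq|p|f(\pm1)$ for $\pm p\geq0$ when $f\geq f(0)=0$. However, as $T\to\infty$ and $p_j\to0$, we have $\ell\to2$, and the tuple $f=0$, $u_1=(4-z)_+$ satisfies $\F(\uu)\to8-\frac{32}3<0$.
\end{remark}

\subsection{Two inequalities on the simplex}
Let $P$ now be the standard simplex, with vertices $e_0,\dots,e_r\in\R^{r+1}$ and barycentric coordinates $x_0,\dots,x_r$. Let $f$ be convex and piecewise linear, and let $a$ be a supporting affine function at the barycenter $p_0$. As in \cite{ZZ}, the divergence theorem for $(f-a)(p-p_0)$ gives
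\begin{equation}\label{simplex}
\int_{\partial P}f\,d\sigma-r(r+1)\int_Pf\,dp\geq(r+1)\int_P(f-a)\,dp .
\end{equation}
We also use the classical sign-change principle. If a function $h$ on an interval has zero mass and zero first moment, and if $\{h<0\}$ is an interval, then $\int fh\geq0$ for convex $f$. To see this, subtract from $f$ its chord over that interval.

\begin{lemma}\label{triangle}
Let $r=2$. Let $\mu$ be a probability measure on $\partial P$ with barycenter $p_0$, whose density is positive and concave on each closed edge. Then $\int f\,d\mu$ is at least the average of $f$ over $P$.
\end{lemma}

\begin{proof}
Let $\mu_i$ be the mass of the edge opposite to $e_i$. By concavity and positivity, the barycenter of $\mu$ on this edge lies in its open middle third. So there is a point $q_i$ of the open edge such that the tent-shaped probability density $T_i$ with apex at $q_i$ has the same barycenter. The density of $\mu-\mu_iT_i$ is concave on each side of $q_i$ and positive at the endpoints. By the sign-change principle, it suffices to treat $\mu=\sum\mu_iT_i$. The barycenter condition then reads
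\begin{equation}\label{balance}
\sum_i\mu_i(q_i-e_i)=0 .
\end{equation}

Extend $f$ to a convex function on $\R^3_{\geq0}$, homogeneous of degree one. Let $U=(U_0,U_1,U_2)$ and $Y$ consist of independent standard exponential variables. Then $\mathbb E f(U)$ is three times the average of $f$ over $P$, and $\mathbb E f(U-U_ie_i+Yq_i)=3\int fT_i$. The function
\[
K(q)=\mathbb E\,\frac{f(U+Yq)-f(U)}Y
\]
is convex on $P$, with subgradient $\nabla K(q):=\mathbb E\,\nabla f(U+Yq)$. Integrating by parts in $Y$ and in $U_i$, we find
\begin{align*}
\langle q_i,\nabla K(q_i)\rangle&=\mathbb E f(U+Yq_i)-\mathbb E f(U),\\
\langle e_i,\nabla K(q_i)\rangle&=\mathbb E f(U+Yq_i)-\mathbb E f(U-U_ie_i+Yq_i).
\end{align*}
We must therefore show that $\sum\mu_i\langle q_i-e_i,\nabla K(q_i)\rangle\geq0$.

The segment $[q_i,e_i]$ crosses the segment joining the other two points $q_j$. Hence $\mu_i(q_i-e_i)=\sum_{j\neq i}c_{ij}(q_i-q_j)$ with $c_{ij}\geq0$. The vectors $q_i$ are linearly independent, so \eqref{balance} gives $\sum_jc_{ij}=\sum_jc_{ji}$ for each $i$. Consequently
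\[
\sum_{i,j}c_{ij}\langle q_i-q_j,\nabla K(q_i)\rangle\geq\sum_{i,j}c_{ij}\big(K(q_i)-K(q_j)\big)=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{corner}
Let $r\geq2$. Let $\phi(s)=s$, or $\phi(s)=\min(s,\kappa(1-s))$ with $\kappa\geq\frac{r+3}{r-1}$. There is an affine function $L$ such that
\[
\int_{\partial P}f\,\phi(x_j)\,d\sigma\geq\int_Pf\,L(x_j)\,dp
\]
for all convex piecewise linear $f$.
\end{lemma}

\begin{proof}
The slice $\{x_j=s\}$ is a simplex of dimension $r-1$ and size $1-s$. Applying \eqref{simplex} to each slice, we see that the left-hand side is at least $r(r-1)\int_Pf\,h(x_j)\,dp$, where $h=\phi/(1-s)$.

Let $L_h$ be the affine function with the same mass and first moment as $h$ for the measure $(1-s)^{r-1}ds$. The average of $f$ over the slice is convex in $s$. By the sign-change principle, it suffices to show that $\{h<L_h\}$ is an interval, and then $L=r(r-1)L_h$ works.

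This is clear for the convex function $h_0=s/(1-s)$, and a computation gives $L_{h_0}(1)=\frac{r+3}{r-1}$. Now let $h=\min(h_0,\kappa)$. The functions $h$ and $h_0-h$ are nonnegative and nondecreasing, so $L_h$ and $L_{h_0}-L_h$ have nonnegative mean and slope. Thus $L_h\leq L_h(1)\leq L_{h_0}(1)\leq\kappa$ on $[0,1]$. The set $\{h<L_h\}$ then equals $\{h_0<L_h\}$, which is an interval.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
The two conditions in the statement are necessary, and together they mean that $\ell=0$. Assume that they hold. After scaling $\alpha$, the polytope $P$ is the standard simplex. All fibers are reduced, so $\chi=2-2\g$. By Lemma \ref{chi} we can choose $0<\varepsilon<\min V$. For a suitable constant $c$,
\[
\frac12\F_P(f)=\varepsilon\Big(\int_{\partial P}f\,d\sigma-r(r+1)\int_Pf\,dp\Big)+\Big(\int_{\partial P}f\,(V-\varepsilon)\,d\sigma-c\int_Pf\,dp\Big).
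\]
Both brackets vanish on affine functions. By \eqref{simplex} and Theorem \ref{thm1}, it suffices to show that the second one is nonnegative. The resulting extremal metric then has scalar curvature $\ell=0$.

In case (1), the function $V-\varepsilon$ is positive and concave, and Lemma \ref{triangle} applies.

In case (2), blowing up a point with moment $e_j$ and weight $a$ gives a singular fiber with $\Psi=-(x_j-1+a)_+$, up to an affine function. So $V-\varepsilon$ is the sum of $\sum_j(V(e_j)-\varepsilon)x_j$ and of the functions
\[
ax_j-(x_j-1+a)_+=a\min\big(x_j,\kappa(1-x_j)\big),\qquad\kappa=\frac{1-a}a .
\]
The hypothesis $a\leq\frac{n-2}{2n}$ means that $\kappa\geq\frac{r+3}{r-1}$. By Lemma \ref{corner}, there is an affine function $L$ with $\int_{\partial P}f(V-\varepsilon)\,d\sigma\geq\int_PfL\,dp$ for all convex $f$. Testing on affine functions gives $L=c$, as required.

It remains to give a counterexample for $n=4$. Let $r=3$, $\g=k=6$ and $s=x_0+x_1$, and take
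\[
\Psi_{y_i}=\min\big(0,s-\tfrac12\big),\qquad V=\tfrac1{12}+3\min(s,1-s).
\]
These data describe the blow-up of a split $\PP^3$-bundle along a line in each of six fibers, and all fibers are reduced. The map $s$ pushes $d\sigma$ forward to $2\,ds$, and $dp$ to $s(1-s)\,ds$. With $\ell=0$, formula \eqref{FP} therefore reads, for $f=f(s)$,
\[
\F_P(f)=2\int_0^1f(s)\big(2V-10\,s(1-s)\big)\,ds .
\]
This vanishes for $f=1$. The symmetries of $V$ act transitively on the vertices of $P$, so $\F_P$ vanishes on all affine functions. Thus $\ell$ is indeed zero. But $\F_P(|s-\frac12|)=-\frac1{24}$, so by Theorem \ref{thm1} the class contains no scalar-flat K\"ahler metric. \qed

\end{document}
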